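\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\dlhd}{\mathrel{\dot{\lhd}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}

\title[Suslin trees at $\aleph_{\omega+1}$ and SCH]{Suslin Trees at $\aleph_{\omega+1}$ and the Singular Cardinal Hypothesis}
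\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, relative to large cardinals, that the failure of the singular cardinal hypothesis at $\aleph_\omega$ does not imply the existence of an $\aleph_{\omega+1}$-Suslin tree. In our model $\aleph_\omega$ is a strong limit, $2^{\aleph_\omega}=\aleph_{\omega+2}$, there are no $\aleph_{\omega+1}$-Suslin trees, and the tree property holds at $\aleph_{\omega+2}$. We make a supercompact cardinal into $\aleph_\omega$ by Prikry forcing with interleaved collapses, after a preparatory iteration that adds antichains to the Prikry names for trees. With Radin forcing the same proof works at $\aleph_{\omega_1}$.
\end{abstract}

\maketitle

\section{Introduction}

Stronger conditions are smaller, and $\parallel$ and $\perp$ denote compatibility and incompatibility. A poset is \emph{$\kappa$-closed} if its descending sequences of length less than $\kappa$ have lower bounds. The collection of sets hereditarily of size less than $\chi$ is $\mathcal H(\chi)$.

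For $\lambda$ regular, a \emph{$\lambda$-tree} is a tree of height $\lambda$ whose levels have size less than $\lambda$. It is \emph{Aronszajn} if it has no chain of size $\lambda$, \emph{Suslin} if it also has no antichain of size $\lambda$, and \emph{well-pruned} if every node has extensions on all higher levels. Our concern is with the trees that must exist on $\kappa^+$ when $\kappa$ is a singular strong limit and $2^\kappa>\kappa^+$, that is, when the singular cardinal hypothesis (SCH) fails at $\kappa$.

Magidor and Shelah \cite{MS} built a model with no $\aleph_{\omega+1}$-Aronszajn trees, but SCH holds at $\aleph_\omega$ there. Woodin asked whether the failure of SCH at $\aleph_\omega$ produces such a tree; see \cite{Foreman,Neeman}. Neeman \cite{Neeman} gave a negative answer for a large singular cardinal, Sinapova \cite{Sinapova} brought this down to $\aleph_{\omega^2}$, and Sinapova and Unger \cite{SU} added the tree property at $\aleph_{\omega^2+2}$. These constructions use diagonal Prikry forcing and do not reach $\aleph_\omega$. At $\aleph_\omega$ itself Friedman and Halilovi\'c \cite{FH} obtained the tree property at the double successor, but to our knowledge it has been open whether even Suslin trees can be avoided at the first successor when SCH fails.

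One obstacle is that singularising a cardinal tends to create Suslin trees. Brodsky and Rinot \cite{BR} proved that if $\kappa$ is inaccessible and $2^\kappa=\kappa^+$, then every $\kappa^+$-cc forcing of size at most $\kappa^+$ that makes $\kappa$ a singular cardinal adds a $\kappa^+$-Suslin tree. Another is that the method of Laver and Shelah \cite{LS} for destroying Suslin trees applies to successors of regular cardinals. Golshani and Hayut \cite{GH} use it at all such cardinals at once, and leave successors of singulars open. We prove the following.

\begin{theorem}\label{main}
Suppose there are three supercompact cardinals, and let $\tau$ be $\omega$ or $\omega_1$. Then in some forcing extension:
\begin{enumerate}
\item $\aleph_\tau$ is a strong limit and $2^{\aleph_\tau}=\aleph_{\tau+2}$.
\item There are no $\aleph_{\tau+1}$-Suslin trees. In fact, forcing with any well-pruned $\aleph_{\tau+1}$-Aronszajn tree collapses $\aleph_{\tau+1}$.
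\item There are no $\aleph_{\tau+2}$-Aronszajn trees.
\end{enumerate}
For (1) and (2) the largest of the three cardinals need only be inaccessible.
\end{theorem}

So the version of Woodin's question for Suslin trees has a negative answer. We make no claim about the version for Aronszajn trees, since our models contain special ones. The proof also shows that the hypothesis $2^\kappa=\kappa^+$ cannot be dropped from the result that Prikry forcing adds a Suslin tree. Nor can it be dropped from the theorem of Ben-David and Shelah \cite{BS}, which for a singular strong limit $\kappa$ with $2^\kappa=\kappa^+$ derives a distributive $\kappa^+$-Aronszajn tree from a special one.

The main idea comes from the work on universal graphs of D\v zamonja and Shelah \cite{DS}, its continuations \cite{CDMMS,CDM}, and especially the thesis of Davis \cite{Davis}. While $\kappa$ is still supercompact, one adds functions on $\kappa^+$ using conditions that make promises about names in the singularising forcing that is to come. Davis controls these names by reducing each Boolean name to a name in the forcing of lower parts. We use the same reduction to replace a name for a tree by $\kappa$-many names for trees in $\kappa$-cc forcings. Two new difficulties arise. The chain condition no longer follows from a $\Delta$-system argument, and the reduced trees may have cofinal branches even when the original tree has none.

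In Section \ref{singularising} we list the properties required of the singularising forcing $\bR$ and verify them in our examples. In Section \ref{trees} we isolate two principles about the ground model which give (2) and (3) after forcing with $\bR$. Section \ref{collapse} treats a version $\bM$ of Mitchell's forcing \cite{Mitchell}, which keeps the number of branches small and leaves $\kappa^+$ generically measurable. In Section \ref{preparatory} we define the preparatory forcing and prove that its iterations have the $\kappa^+$-cc. That proof adapts the argument of \cite{LS}; names for trees were specialised in \cite{GH}, and wide trees in \cite{GS}. The pieces are assembled in Section \ref{construction}.

\section{Lower parts and the singularising forcing $\bR$}\label{singularising}

\subsection{Frames}

\begin{setting}
Let $\kappa$ be a Mahlo cardinal and $I$ the set of inaccessible cardinals below $\kappa$.
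\end{setting}

\begin{definition}
A \emph{frame} is a sequence $\vec\bC=\langle\bC_\nu\mid\nu\in I\rangle$ of pairwise disjoint, non-empty, $\kappa$-cc posets contained in $V_\kappa$. Their members are called \emph{lower parts}. Writing $s'\leq s$ implies that $s'$ and $s$ lie in the same $\bC_\nu$, and $\Vdash_{\bC_\nu}\varphi$ means that every member of $\bC_\nu$ forces $\varphi$.
\end{definition}

\begin{definition}\label{built}
A poset $\bR$ is \emph{built on} $\vec\bC$ if there is a map $\ell$ from $\bR$ onto the set of lower parts with the following properties.
\begin{enumerate}[(R1)]
\item If $s\leq\ell(p)=\ell(q)$ then there is $r\leq p,q$ with $\ell(r)=s$.
\item For every $p$ and every statement $\varphi$ there is $q\leq p$ deciding $\varphi$ with $\ell(q)\leq\ell(p)$.
\item Let $J$ be $\bR$-generic over $V$. Then $\kappa$ is a cardinal of $V[J]$, and in $V[J]$ there are a limit ordinal $\tau<\kappa$, a continuous increasing sequence $\langle\kappa_i\mid i<\tau\rangle$ from $I$ that is cofinal in $\kappa$, and a sequence of downward directed sets $J_i\subseteq\bC_{\kappa_i}$, such that:
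\begin{enumerate}[(a)]
\item Every club subset of $\kappa$ in $V$ contains $\kappa_i$ for all large $i$.
\item $J_i$ meets every maximal antichain of $\bC_{\kappa_i}$ that belongs to the ground model's $V_{\kappa_{i+1}}$.
\item Suppose that in $V$ we choose, for each lower part $s$ and $\xi<\kappa$, a condition $p_{s,\xi}$ with $\ell(p_{s,\xi})=s$. Then for all large $i$ we have $p_{s,\xi}\in J$ whenever $s\in J_i$ and $\xi<\kappa_{i+1}$.
\end{enumerate}
\end{enumerate}
We write $s\Vdash^*\varphi$ if some $p$ with $\ell(p)=s$ forces $\varphi$.
\end{definition}

By (R1) such an $\bR$ has the $\kappa^+$-cc. Also by (R1), the statements $\varphi$ with $s\Vdash^*\varphi$ are consistent and closed under conjunction and consequence, and they persist when $s$ is strengthened.

\subsection{Prikry forcing with interleaved collapses}\label{prikry}

Suppose $\kappa$ is supercompact and $2^\kappa=\kappa^{++}$. We constrain the collapses by the method of Foreman and Woodin \cite{FW}, as is done in \cite{CDM,Davis}. The short proofs are included.

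Let $Z$ be the set of pairs $(\nu,q)$ with $\nu\in I$ and $q\in\Coll(\nu^{+3},{<}\kappa)$. Call $X\subseteq Z$ \emph{open} if it is closed under strengthening $q$, and put
$$X^\perp:=\{(\nu,q)\in Z\mid\text{there is no }q'\leq q\text{ with }(\nu,q')\in X\}.$$
Let $j:V\rightarrow M$ witness that $\kappa$ is $\kappa^{++}$-supercompact. There are $\kappa^{++}$-many open sets and $\Coll(\kappa^{+3},{<}j(\kappa))^M$ is $\kappa^{+3}$-closed. So it has a member $q^*$ such that $(\kappa,q^*)\in j(X)\cup j(X^\perp)$ for all open $X$. An \emph{upper part} is an open $X$ with $(\kappa,q^*)\in j(X)$. Thus for each open $X$ one of $X$ and $X^\perp$ is an upper part. Upper parts are closed under intersections of fewer than $\kappa$ sets, and under diagonal intersections
$$\triangle_a X_a:=\{(\nu,q)\mid\forall a\in V_\nu:(\nu,q)\in X_a\}.$$

A lower part is a sequence $s=\langle(\nu_k,q_k)\mid k\leq n\rangle$ with $n\geq1$, where $\nu_0=\omega$, the ordinals $\nu_1<\dots<\nu_n$ are in $I$, $q_k\in\Coll(\nu_k^{+3},{<}\nu_{k+1})$ for $k<n$, and $q_n\in\Coll(\nu_n^{+3},{<}\kappa)$. Let $\bC_\nu$ consist of the lower parts with $\nu_n=\nu$, where $s'\leq s$ if the ordinals are the same and $q'_k\leq q_k$ for all $k$. This is a frame, and it depends only on $V_\kappa$.

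The conditions of $\bR$ are pairs $(s,X)$ of a lower part and an upper part, and $\ell(s,X):=s$. We put $(s',X')\leq(s,X)$ if $X'\subseteq X$ and $s'=t\frown u$, where $t\leq s$ and all entries of $u$ lie in $X$.

\begin{lemma}\label{prikryBuilt}
The forcing $\bR$ is built on $\vec\bC$, and it forces that $\kappa=\aleph_\omega$ is a strong limit.
\end{lemma}

\begin{proof}
(R1) is clear. For (R2) call $t$ \emph{good} if $t\Vdash^*\varphi$, and \emph{bad} if no $t'\leq t$ is good. It suffices to show that $s\Vdash^*\neg\varphi$ for bad $s$. The diagonal intersection $Y$ of witnesses to goodness has $(t,Y)\Vdash\varphi$ for every good $t$. Let $O_t$ be the open set of $(\nu,q)$ such that $t\frown(\nu,q)$ is a good lower part. If $O_t$ is an upper part then every extension of $(t,O_t\cap Y)$ that adds an entry forces $\varphi$, so $t$ is good. Hence $O_t^\perp$ is an upper part for each bad $t$. Let $X$ be the diagonal intersection of these.

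Suppose $t\in V_\nu$ is bad and $(\nu,q)\in X$. If $t'\frown(\nu,q')\leq t\frown(\nu,q)$ then $t'$ is bad and lies in $V_\nu$, so $(\nu,q')\notin O_{t'}$. Thus $t\frown(\nu,q)$ is bad. By induction, if $s$ is bad then so is the lower part of every extension of $(s,X)$, and therefore $(s,X)\Vdash\neg\varphi$.

A generic $J$ gives a cofinal sequence $\langle\nu_k\mid k<\omega\rangle$ and filters $g_k$ on $\Coll(\nu_k^{+3},{<}\nu_{k+1})$. Below a condition that mentions $\nu_{n+1}$, the forcing is the product of the first $n+1$ collapses with a forcing like $\bR$ that starts from $\nu_{n+1}$. The latter satisfies (R2) and its direct extensions are $\nu_{n+1}^{+3}$-closed. So $g_0\times\dots\times g_n$ is generic and accounts for all subsets of $\nu_{n+1}$ in $V[J]$. It follows that $\kappa$ is $\aleph_\omega$ and is a strong limit there.

Put $\kappa_i:=\nu_{i+1}$, and let $J_i$ consist of the $\langle(\nu_k,q_k)\mid k\leq i+1\rangle$ with $q_k\in g_k$ for all $k$. We have just proved (b). Say that $X$ is \emph{obeyed at $k$} if $(\nu_k,q)\in X$ for some $q\in g_k$. By density each upper part is obeyed at all large $k$, which gives (a). If $s\in J_i$ and $X$ is obeyed at all $k>i+1$ then $(s,X)$ is compatible with every member of $J$, so it lies in $J$. Since the diagonal intersection of the upper parts of the $p_{s,\xi}$ is eventually obeyed, this gives (c).
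\end{proof}

Omitting the collapses, the same proof shows that Prikry forcing with any normal measure on $\kappa$ is built on the frame of finite increasing sequences from $I$, ordered by equality.

\subsection{Radin forcing with interleaved collapses}\label{radin}

This subsection is needed only for $\tau=\omega_1$. Suppose again that $\kappa$ is supercompact and $2^\kappa=\kappa^{++}$. Let $\bR_{\vec u}$ be the forcing of \cite[Chapter 2, \S\S1--2]{Davis}, for an ultrafilter sequence $\vec u$ of length $\omega_1$ derived from a supercompactness embedding. (The assumption $2^\kappa=\kappa^{+4}$ made there serves only to bound by $\kappa^{+4}$ the number of Boolean values that a constraint has to decide, so $2^\kappa\leq\kappa^{+4}$ is enough.)

Write $\bB(\alpha,\beta)$ for the non-zero part of the completion of $\Coll(\alpha^{+5},{<}\beta)$, regarded as a subset of $V_\beta$. A condition has the form $s\frown((\vec u,h))$. Here $s$ is a finite sequence of triples $(\vec w,e,q)$, in which $\vec w$ is an ultrafilter sequence on some $\kappa(\vec w)<\kappa$, and the upper part $h$ assigns a member of $\bB(\kappa(\vec w),\kappa)$ to almost every $\vec w$. We quote the following from \cite{Davis}.
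\begin{enumerate}[(i)]
\item Any two upper parts have a common extension. Given upper parts $h_a$ for $a\in V_\kappa$ there is one upper part that, for each $a$, is below $h_a$ on the $\vec w$ with $a\in V_{\kappa(\vec w)}$.
\item $\bR_{\vec u}$ has the Prikry property.
\item A generic $J$ gives a sequence $\langle\vec w_k,g_k\rangle$ of limit length less than $\kappa$, such that the $\kappa(\vec w_k)$ enumerate a club in $\kappa$, and $J$ induces a generic filter on each $\bR_{\vec w_k}\times\bB(\kappa(\vec w_k),\kappa(\vec w_{k+1}))$, with second factor $g_k$. Each upper part $h$ is \emph{obeyed} at all large $k$, meaning that $\vec w_k\in\dom h$ and $h(\vec w_k)$ is above a member of $g_k$. If $s$ belongs to the $k$th induced filter and $h$ is obeyed at all indices above $k$ then $s\frown((\vec u,h))\in J$.
\item Below a suitable condition the sequence has length $\omega_1$, this cardinal is preserved, and $\kappa$ becomes $\aleph_{\omega_1}$. The factorisation used to prove this shows that each bounded subset of $\kappa$ is added by some $\bR_{\vec w_k}$, so $\kappa$ remains a strong limit.
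\end{enumerate}

Let $\bC_\nu$ be the poset of lower parts whose last triple has $\kappa(\vec w)=\nu$. It is a disjoint union of fewer than $\kappa$ posets of the form $\bR_{\vec w}\times\bB(\nu,\kappa)$. So we again have a frame that depends only on $V_\kappa$. The dense set of conditions with lower part in this frame is built on it. Indeed (R1) and (R2) are (i) and (ii). For (R3) let $\kappa_i:=\kappa(\vec w_{1+i})$ and let $J_i$ be the corresponding induced filter. Then (a) and (b) follow from (iii), and (c) follows by applying (iii) to the diagonal upper part given by (i).

\section{Trees in the extension by $\bR$}\label{trees}

\begin{setting}
Let $\bR$ be built on a frame $\vec\bC$ and let $J$ be $\bR$-generic over $V$. Fix $\tau$, $\kappa_i$ and $J_i$ as in (R3).
\end{setting}

\subsection{Reducing names to lower parts}

The next lemma is the form we need of Davis's analysis of Boolean names.

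\begin{lemma}\label{local}
Let $\langle\varphi_\xi\mid\xi<\kappa\rangle\in V$ be instances of one formula of the forcing language. For all large $i$ and all $\xi<\kappa_{i+1}$, the statement $\varphi_\xi$ holds in $V[J]$ if and only if $s\Vdash^*\varphi_\xi$ for some $s\in J_i$.
\end{lemma}

\begin{proof}
Choose $p_{s,\xi}$ with lower part $s$ so as to decide $\varphi_\xi$ if possible. By (R2) there is a maximal antichain $A_{\nu,\xi}\subseteq\bC_\nu$ of $s$ for which this is possible, and by the $\kappa$-cc it belongs to $V_\kappa$. For club many $\mu$ we have $A_{\nu,\xi}\in V_\mu$ whenever $\nu,\xi<\mu$. So for large $i$ and $\xi<\kappa_{i+1}$, (R3) gives $s\in J_i\cap A_{\kappa_i,\xi}$ with $p_{s,\xi}\in J$. If $\varphi_\xi$ is true then $s\Vdash^*\varphi_\xi$. If it is false then $s\Vdash^*\neg\varphi_\xi$, and as $J_i$ is directed no $t\in J_i$ has $t\Vdash^*\varphi_\xi$.
\end{proof}

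\begin{definition}
A \emph{tree order} on a regular cardinal $\lambda$ is a transitive relation $\lhd$ contained in the usual order of $\lambda$, such that $x\lhd y$, $x'\lhd y$ and $x<x'$ imply $x\lhd x'$. A \emph{branch} is a downward closed chain that is unbounded in $\lambda$. A set $Y\subseteq\lambda$ is \emph{thick} if each node has at most one immediate successor outside $Y$.
\end{definition}

A tree of size $\lambda$ whose nodes have fewer than $\lambda$ predecessors is isomorphic to a tree order on $\lambda$. If $b$ is a branch and $y\in b$ then $b\cap y=\{x\mid x\lhd y\}$, so distinct branches have bounded intersection.

\subsection{Trees on $\kappa^+$}

\begin{definition}
The principle $\Sp(\vec\bC)$ asserts the following. For each $\nu\in I$ let $\dlhd_\nu$ be a $\bC_\nu$-name for a tree order on $\kappa^+$. Then there are $\bC_\nu$-names $\dot Y_\nu$ for $\dlhd_\nu$-thick sets, injections $e_y:y\rightarrow\kappa$ for $y<\kappa^+$, a function $f:\kappa^+\rightarrow\kappa$ and a club $D\subseteq\kappa$, such that whenever $\nu\in D\cap I$, $x<y$, $f(x)=f(y)$ and $e_y(x)\geq\nu$ we have
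$$\Vdash_{\bC_\nu}\neg(x\in\dot Y_\nu\wedge y\in\dot Y_\nu\wedge x\dlhd_\nu y).$$
\end{definition}

\begin{proposition}\label{antichains}
Assume $\Sp(\vec\bC)$ holds in $V$. In $V[J]$ let $\lhd$ be a tree order on $\kappa^+$. Then some union $X$ of $\kappa$-many antichains contains all but at most $|\tau|$ of the immediate successors of each node.
\end{proposition}

\begin{proof}
Take a name $\dlhd$ for $\lhd$ that every condition forces to be a tree order. For $K$ generic on $\bC_\nu$, define $x\lhd_\nu y$ to hold if $s\Vdash^*x\dlhd y$ for some $s\in K$. By the remarks after Definition \ref{built} this is a tree order. Moreover if $s\in K$ and $s\Vdash^*$ ``$y$ is an immediate successor of $z$'', then $y$ is an immediate $\lhd_\nu$-successor of $z$. Apply $\Sp(\vec\bC)$ to the names $\dlhd_\nu$.

In $V[J]$ let $Y_i$ be the set of $y$ such that some $s\in J_i$ forces $y\in\dot Y_{\kappa_i}$, and let $Z_i$ be the set of $y$ such that some $s\in J_i$ forces $y\notin\dot Y_{\kappa_i}$. For fixed $y$ we can choose in each $\bC_\nu$ a maximal antichain deciding whether $y\in\dot Y_\nu$, so by (a) and (b) we have $y\in Y_i\cup Z_i$ for all large $i$. Define
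$$X:=\{y\mid y\in Y_i\text{ for all large }i\}.$$

Fix a node $z$. By thickness and the directedness of $J_i$, for each $i$ there is at most one $y\in Z_i$ such that some $s\in J_i$ has $s\Vdash^*$ ``$y$ is an immediate successor of $z$''. Let $y$ be an immediate successor of $z$ other than these at most $|\tau|$ nodes. Lemma \ref{local} gives $y\notin Z_i$ for all large $i$, so $y\in X$.

For $y\in X$ use Lemma \ref{local} to choose $i(y)$ such that for all $i\geq i(y)$:
\begin{itemize}
\item $y\in Y_i$ and $\kappa_i\in D$.
\item If $x\lhd y$ and $e_y(x)<\kappa_{i+1}$ then $s\Vdash^*x\dlhd y$ for some $s\in J_i$.
\end{itemize}
Divide $X$ into $\kappa$-many pieces according to the values of $f(y)$ and $i(y)$. Suppose that $x\lhd y$ lie in the same piece and that $e_y(x)\geq\kappa_{i(y)}$. By continuity there is $i\geq i(y)$ with $\kappa_i\leq e_y(x)<\kappa_{i+1}$. A single $s\in J_i$ then forces that $x,y\in\dot Y_{\kappa_i}$ and $x\dlhd_{\kappa_i}y$, which contradicts the choice of $f$ and $D$.

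So $e_y$ maps the predecessors of $y$ in its piece into $\kappa_{i(y)}$, and they have order type less than $\kappa$. Dividing each piece according to this order type gives $\kappa$-many antichains.
\end{proof}

\begin{corollary}\label{noSuslin}
Assume $\Sp(\vec\bC)$ holds in $V$. Then in $V[J]$ there are no $\kappa^+$-Suslin trees, and forcing with any well-pruned $\kappa^+$-Aronszajn tree collapses $\kappa^+$.
\end{corollary}

\begin{proof}
Every $\kappa^+$-tree has a well-pruned subtree of the same height, so let $T$ be well-pruned and Aronszajn. By Kurepa's lemma a tree of height $\kappa^+$ whose levels have size at most $|\tau|<\kappa$ has a cofinal branch. Hence each node of $T$ has more than $|\tau|$ extensions on all sufficiently high levels. Restricting to a suitable unbounded set of levels, we may assume that each node has more than $|\tau|$ immediate successors.

The set $X$ of Proposition \ref{antichains} is now dense in $T$. It has size $\kappa^+$, so one of its antichains does too. A generic branch meets $X$ on unboundedly many levels but meets each antichain at most once, so it collapses $\kappa^+$.
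\end{proof}

\subsection{Trees on $\kappa^{++}$}

We use a weak form of the guessing models of Viale and Wei\ss\ \cite{VW}. The proof, which recovers a branch from the chains given by individual lower parts, is in the spirit of \cite{Neeman,SU}.

\begin{definition}\label{guessing}
We say that \emph{guessing holds at $\kappa^{++}$} if for all large regular $\chi$ and all $a\in\mathcal H(\chi)$ there is $N\prec\mathcal H(\chi)$ containing $a$, such that $\gamma:=N\cap\kappa^{++}$ is an ordinal strictly between $\kappa^+$ and $\kappa^{++}$, and:
\begin{enumerate}
\item Each subset of $N$ of size at most $\kappa$ is contained in a member of $N$ of size at most $\kappa$.
\item If all proper initial segments of $x\subseteq\gamma$ lie in $N$ then $x=x^*\cap\gamma$ for some $x^*\in N$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{treeProperty}
If guessing holds at $\kappa^{++}$ in $V$ then there are no $\kappa^{++}$-Aronszajn trees in $V[J]$.
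\end{proposition}

\begin{proof}
Present a given $\kappa^{++}$-tree as a tree order $\lhd$, with a name $\dlhd$ that every condition forces to be a tree order. For each lower part $s$ we have in $V$ the tree order defined by $x\lhd_sy$ iff $s\Vdash^*x\dlhd y$. Take $N$ and $\gamma$ as in Definition \ref{guessing}, with $N$ containing $\vec\bC$, $\bR$, $\ell$, $\dlhd$ and a name for $\langle J_i\mid i<\tau\rangle$. By (1) we have $\cf\gamma>\kappa$. The chain condition gives $N[J]\cap\kappa^{++}=\gamma$, so the nodes on levels below $\gamma$ are exactly the ordinals below $\gamma$.

Fix a node $y$ on level $\gamma$ and put $b_s:=\{x<\gamma\mid x\lhd_sy\}$. If $b_s$ is unbounded in $\gamma$ then its proper initial segments lie in $N$. So by (2) and elementarity $b_s=B_s\cap\gamma$ for some branch $B_s\in N$ of $\lhd_s$. By (1) all these $B_s$ belong to some $\mathcal B\in N$ of size at most $\kappa$. Choose $z\lhd y$ above all the bounded $b_s$, and above $B\cap B'$ whenever $B\neq B'$ are members of $\mathcal B$ that are branches of the same $\lhd_s$.

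Let $B'_s$ be the unique branch of $\lhd_s$ in $\mathcal B$ that contains $z$, or the empty set if there is none. The sequence of the $B'_s$ belongs to $N$, and $B'_s\cap\gamma=b_s$ whenever $z\lhd_sy$. Let $B$ be the set of $x$ such that, for all large $i$, there is $s\in J_i$ with $x\in B'_t$ for every $t\leq s$ in $J_i$. Then $B\in N[J]$.

Fix $x<\gamma$. By Lemma \ref{local}, for all large $i$ some $s\in J_i$ has $z\lhd_sy$, and $x\lhd y$ holds exactly when some $s\in J_i$ has $x\in b_s$. As $J_i$ is directed it follows that $x\in B$ iff $x\lhd y$. So $B\cap\gamma$ is a chain unbounded in $\gamma$, and by elementarity $B$ is a chain of size $\kappa^{++}$.
\end{proof}

\section{The collapsing forcing $\bM$}\label{collapse}

\begin{setting}\label{cardinals}
Let $\kappa<\lambda$ be supercompact and $\theta>\lambda$ inaccessible. Assume that the supercompactness of $\kappa$ is indestructible by $\kappa$-directed closed forcing, and that of $\lambda$ by $\lambda$-directed closed forcing.
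\end{setting}

To arrange this, apply Laver's preparation \cite{Laver} to $\kappa$, and then apply it to $\lambda$ starting above $\kappa$. If $\theta$ was supercompact it remains so.

\subsection{Defining the forcing $\bM$}

For $\alpha\leq\theta$ put $\bL_\alpha:=\Coll(\kappa,{<}\lambda)\times\Add(\kappa,\alpha)$, which is $\kappa$-directed closed and $\lambda$-cc. Let $E$ be the set of successor cardinals between $\lambda$ and $\theta$. Let $\bA$ consist of the functions $a$ with domain in $[E]^{<\lambda}$ such that each $a(\alpha)$ is a nice $\bL_\alpha$-name for a member of $\Coll(\lambda,\alpha)$. Put $a'\leq a$ if $\dom a'\supseteq\dom a$ and $\Vdash a'(\alpha)\supseteq a(\alpha)$ for all $\alpha\in\dom a$. Then $\bA$ is $\lambda$-directed closed.

The forcing $\bM$ has the same conditions as $\bL_\theta\times\bA$, but $(l',a')\leq(l,a)$ means that $l'\leq l$, $\dom a'\supseteq\dom a$, and $l'\upharpoonright\alpha\Vdash a'(\alpha)\supseteq a(\alpha)$ for all $\alpha\in\dom a$.

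We recall the usual properties of such forcings \cite{Mitchell,Abraham}. The poset $\bM$ is $\kappa$-directed closed, $\theta$-cc and contained in $V_\theta$. By mixing names, any extension of $(l,a)$ in $\bM$ is equivalent in $\bM$ to an extension of $(l,a)$ in $\bL_\theta\times\bA$. So the identity is a projection from this product onto $\bM$.

Let $G$ be $\bM$-generic and $W:=V[G]$. By Easton's lemma each set of fewer than $\lambda$ ordinals in $W$ is covered by such a set in $V$. In $W$ we have $\lambda=\kappa^+$ and $2^\kappa=2^\lambda=\theta=\kappa^{++}$. We write $\bM_\gamma$, $\bA_\gamma$ and $G_\gamma$ for the restrictions to co-ordinates below $\gamma$, and $\bA^\gamma$ for the rest of $\bA$.

\subsection{Properties of $\bM$}

\begin{lemma}\label{filters}
In $W$ there are a $\kappa$-closed poset $\bS$ and proper $\lambda$-complete filters $F_r$ on $\lambda$, for $r\in\bS$, such that:
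\begin{enumerate}
\item $F_r$ contains all clubs and $\{\xi\mid\cf\xi=\kappa\}$, and $F_{r'}\supseteq F_r$ when $r'\leq r$.
\item If $X\notin F_r$ then $\lambda-X\in F_{r'}$ for some $r'\leq r$.
\item If $g$ is regressive on a set in $F_r$ then $g$ is constant on a set in $F_{r'}$ for some $r'\leq r$. In particular this holds for any $g$ with at most $\kappa$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bS_0:=\{a\in\bA\mid(1,a)\in G\}$ with the ordering of $\bA$. This is equivalent to the quotient of $\bL_\theta\times\bA$ by $G$, so it extends $W$ to a model $V[A][L]$ with $L\times A$ generic for the product. It is $\kappa$-closed. For a descending sequence $\langle a_i\rangle$ of length less than $\kappa$ lies in $V$, and by genericity some member of $G$ is below all the $(1,a_i)$. That member is also below $(1,a)$, where $a$ names the co-ordinatewise union.

In $V[A]$ the cardinal $\lambda$ is measurable; let $j$ be the ultrapower by a normal measure. Then $j$ maps $\bL_\theta$ onto the factor of $j(\bL_\theta)=\Coll(\kappa,{<}j(\lambda))\times\Add(\kappa,j(\theta))$ with co-ordinates in $\lambda$ and $j``\theta$. The complementary factor $\bS_1$ is $\kappa$-closed in $V[A][L]$, and after forcing with it $j$ lifts to $V[A][L]$. In the target model $\lambda$ has cofinality $\kappa$. So we may take $\bS:=\bS_0*\dot\bS_1$ and $F_r:=\{X\mid r\Vdash\lambda\in j(X)\}$.
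\end{proof}

The next lemma says that the approximation property of Mitchell's forcing survives any $\lambda$-cc forcing taken from an intermediate model.

\begin{lemma}\label{approximation}
Let $\gamma\in(\lambda,\theta)$ be a limit cardinal of $V$, let $\bP$ be a $\lambda$-cc poset in $V[G_\gamma]$, and let $H$ be $\bP$-generic over $W$. Put $U:=V[G_\gamma][H]$. If $b\in W[H]$ is a set of ordinals and $b\cap x\in U$ for all $x\in V$ of size less than $\lambda$, then $b\in U$.
\end{lemma}

\begin{proof}
Suppose $((l,a),\dot p)\in\bM*\dot\bP$ forces that $\dot b$ is a counterexample, where $\dot\bP$ and $\dot p$ are $\bM_\gamma$-names. Since $\lambda$ is Mahlo in $V$ we can take $N\prec\mathcal H(\chi)$ in $V$ containing all these objects, such that $\delta:=N\cap\lambda$ is inaccessible and less than $\lambda$, $|N|=\delta$ and ${}^{<\delta}N\subseteq N$.

We define $a^*\leq a$. Let $a^*\upharpoonright\gamma$ be a lower bound for a descending $\delta$-sequence in $\bA_\gamma\cap N$ that starts with $a\upharpoonright\gamma$ and meets every dense set in $N$. For the remaining co-ordinates, note that after forcing with $\Coll(\kappa,{<}\lambda)$ the poset $\bA^\gamma\cap N$ is $\kappa$-closed and has size $\kappa$. So in that extension $\Add(\kappa,1)$ projects onto its part below $a\upharpoonright[\gamma,\theta)$. Let $\dot K$ name the filter on $\bA^\gamma\cap N$ obtained in this way from the Cohen set with index $\gamma+\delta$. This index is outside $N$ and is below every member of $E-\gamma$. For $\alpha\in N\cap(E-\gamma)$ we can therefore let $a^*(\alpha)$ be an $\bL_\alpha$-name for the union of the values of the $a'(\alpha)$ with $a'\in\dot K$.

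We may now assume that $((l,a^*),\dot p)\in G*H$. The filter $G_\gamma$ is the projection of a generic for $\bL_\gamma\times\bA_\gamma$ whose second factor contains the $N$-generic condition $a^*\upharpoonright\gamma$. The forcing $\bL_\gamma$ is still $\lambda$-cc after $\bA_\gamma$, and $\bP$ is $\lambda$-cc in $V[G_\gamma]$, so $N[G_\gamma][H]\cap V=N$.

Let $\bT:=\Add(\kappa,\theta-\gamma)\times\bA^\gamma$ with the product ordering, and let $t_0\in\bT$ be the tail of $(l,a)$. In $U$ we regard members of $\bT$ as conditions in $\bM/G_\gamma$, the forcing that leads from $U$ to $W[H]$. There $t_0$ forces $\dot b\notin U$. So by mixing, each $t\leq t_0$ in $\bT$ has two extensions in $\bT$ that disagree about whether $\xi\in\dot b$, for some $\xi$. If $t\in N$ then by elementarity $\xi$ and the two extensions can be found in $N$.

The Cohen sets with indices in $[\gamma,\theta)$ are jointly generic over $U$. Hence those with indices in $N$, together with $K$, form a filter on $\bT\cap N$ that is generic over $U$ and contains $t_0$. This filter is contained in $G$, because if $l'$ forces $a'\in\dot K$ then $(l',a^*)\leq(l',a')$ in $\bM$. By density and the previous paragraph, $b\cap N$ differs from every set in $U$. This is a contradiction.
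\end{proof}

\begin{corollary}\label{fewBranches}
In any extension of $W$ by a $\lambda$-cc poset of size at most $\lambda$, each tree order on $\lambda$ has at most $\lambda$ branches.
\end{corollary}

\begin{proof}
By the $\theta$-cc, a copy of the poset and a name for the order belong to $V[G_\gamma]$ for some limit cardinal $\gamma<\theta$. The proper initial segments of any branch then lie in $U$, so by Lemma \ref{approximation} the branch does too. As $\theta$ is inaccessible in $U$, there are fewer than $\theta=\lambda^+$ branches.
\end{proof}

\section{The preparatory forcing $\bQ$}\label{preparatory}

\begin{setting}
Work in $W$. Fix a frame $\vec\bC$, injections $e_y:y\rightarrow\kappa$ for $y<\lambda$, and $\bS$ and $F_r$ as in Lemma \ref{filters}. Note that $\vec\bC$ remains a frame after any $\kappa$-closed forcing.
\end{setting}

\subsection{Defining the forcing $\bQ$}

The following definition will be applied in $\kappa$-closed extensions of $W$. Its last clause takes the place of the clause in \cite{Davis} that makes names for graphs agree.

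\begin{definition}\label{defQ}
A \emph{task} is a sequence $\langle\dlhd_\nu\mid\nu\in I\rangle$ in which $\dlhd_\nu$ is a $\bC_\nu$-name for a tree order on $\lambda$ with no branches. The associated forcing $\bQ$ has conditions $(c,f)$ such that:
\begin{enumerate}
\item $c$ is a closed bounded subset of $\kappa$ with $0\in c$.
\item $f$ is a partial function from $\lambda$ to $\kappa$ of size less than $\kappa$.
\item $e_y(x)<\max c$ for all $x<y$ in $\dom f$.
\item If $\nu\in c\cap I$, $x<y$, $f(x)=f(y)$ and $e_y(x)\geq\nu$, then $\Vdash_{\bC_\nu}\neg(x\dlhd_\nu y)$.
\end{enumerate}
We put $(c',f')\leq(c,f)$ if $c'$ end-extends $c$ and $f'\supseteq f$.
\end{definition}

A directed set of fewer than $\kappa$ conditions has a \emph{limit}, formed from the closure of the union of the sets $c$ and the union of the functions $f$. The limit is a condition, since by (3) a new top point of $c$ creates no instance of (4). So $\bQ$ is $\kappa$-directed closed. We can add any $y$ to $\dom f$ by giving it an unused value and placing a large successor ordinal on top of $c$. Hence $\bQ$ adds a club $D\subseteq\kappa$ and a total function $f:\lambda\rightarrow\kappa$ that satisfy (4) with $D$ in place of $c$.

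Now let $\langle\bP_\alpha,\dot\bQ_\beta\mid\alpha\leq\theta,\beta<\theta\rangle$ be any ${<}\kappa$-support iteration of such forcings. As no new sequences of length less than $\kappa$ are added, we can take $\bP_\alpha$ to consist of functions $p$ with domain in $[\alpha]^{<\kappa}$, where each $p(\beta)=(c^p_\beta,f^p_\beta)$ is an actual pair in $W$ that $p\upharpoonright\beta$ forces to be in $\dot\bQ_\beta$. The ordering and the limits are co-ordinatewise, so $\bP_\alpha$ is $\kappa$-directed closed. We also have $|\bP_\alpha|\leq\lambda$ for $\alpha<\theta$. We shall use the words ``extends'' and ``limit'' for all functions of this shape, whether or not they are conditions.

\subsection{Twins}

For $\alpha<\theta$ write $\alpha$ as a continuous increasing union of sets $\Omega^\alpha_\xi$ of size at most $\kappa$, for $\xi<\lambda$. For $p\in\bP_\alpha$ let $p|\xi$ be the function with domain $\dom p\cap\Omega^\alpha_\xi$ that sends $\beta$ to $(c^p_\beta,f^p_\beta\upharpoonright\xi)$. It need not be a condition.

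\begin{definition}
A \emph{system} for $\bP_\alpha$ is a pair $P=(r,\langle p_\xi\mid\xi<\lambda\rangle)$ with $r\in\bS$ and $p_\xi\in\bP_\alpha$. We put $F_P:=F_r$, and $\forall_P\xi:\varphi(\xi)$ means that $\{\xi\mid\varphi(\xi)\}\in F_P$. Systems are ordered by $P'\leq P$ if $r'\leq r$ and $\forall_{P'}\xi:p'_\xi\leq p_\xi$.

The system $P$ \emph{has trace $h$} if $\forall_P\xi:p_\xi|\xi=h$. Two systems are \emph{twins} if they have the same trace.
\end{definition}

The conditions of a system called $Q$ will be written $q_\zeta$. We make three observations.

First, any system acquires a trace once $r$ is suitably strengthened. If $\cf\xi=\kappa$ then $p_\xi|\xi=p_\xi|\eta$ for some $\eta<\xi$, and for each $\eta$ there are at most $\kappa$ possible values. So we apply Lemma \ref{filters}(3) twice.

Second, a descending sequence of fewer than $\kappa$ systems has a lower bound, which we again call a limit. To form it, take a lower bound in $\bS$, and then take the limit of the $\xi$th conditions for almost every $\xi$. If the systems have traces then the trace of the limit is the limit of their traces. In particular limits of twins are twins.

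Third, if $\beta<\alpha$ then $\Omega^\alpha_\xi\cap\beta=\Omega^\beta_\xi$ for club many $\xi$. So twins for $\bP_\alpha$ restrict to twins for $\bP_\beta$. If we extend the restrictions to new twins and put back the co-ordinates in $[\beta,\alpha)$, we obtain twins for $\bP_\alpha$ below the original ones.

We shall prove the following statement by induction on $\alpha<\theta$.
\begin{itemize}
\item[$(\dagger_\alpha)$] If $P$ and $Q$ are twins for $\bP_\alpha$, $X\in F_P$ and $X'\in F_Q$, then there are $\xi\in X$ and $\zeta\in X'$ with $\xi<\zeta$ and $p_\xi\parallel q_\zeta$.
\end{itemize}
A system with a trace is its own twin, so $(\dagger_\alpha)$ implies that $\bP_\alpha$ is $\lambda$-cc.

Identify $u\in\bP_\alpha$ with the constant system $(1,\langle u\mid\xi<\lambda\rangle)$. By Lemma \ref{filters}(2), $u\perp P$ is equivalent to $\forall_P\xi:u\perp p_\xi$. If $\bP_\alpha$ is $\lambda$-cc then by Lemma \ref{filters}(3) its maximal antichains remain maximal among systems, so it is a complete subposet of the poset of systems. For $H$ generic on $\bP_\alpha$, say that $P$ \emph{survives} $H$ if it belongs to the quotient, that is, if it is compatible with every $u\in H$. We shall repeatedly use the standard fact that a dense set from $W$ is also dense in the quotient.

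\begin{lemma}\label{survival}
Assume $(\dagger_\alpha)$, and let $P$ and $Q$ be systems for $\bP_\alpha$.
\begin{enumerate}[(a)]
\item If they are twins then some condition forces that both survive.
\item If both survive a generic $H$ then there are twins $P'\leq P$ and $Q'\leq Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise there is a maximal antichain $A_0\cup A_1$ of $\bP_\alpha$ such that the members of $A_0$ are incompatible with $P$ and those of $A_1$ with $Q$. It has size at most $\kappa$. So almost every $p_\xi$ is incompatible with all of $A_0$, and almost every $q_\zeta$ with all of $A_1$. Such $p_\xi$ and $q_\zeta$ have no common extension, which contradicts $(\dagger_\alpha)$.

(b) If a surviving system has trace $h$ then some $u\in H$ extends $h$. For otherwise some $u\in H$ has no extension that extends $h$, and this $u$ is incompatible with the system. Next, given $u\in H$, any surviving system has a surviving extension that is below $u$ and has a trace. This trace extends $u$, since $u|\xi=u$ for all large $\xi$.

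Alternating between the two sides, we find in $W[H]$ descending sequences of surviving systems $P_n\leq P$ and $Q_n\leq Q$ with traces $h_n$ and $k_n$, such that $k_n$ extends $h_n$ and $h_{n+1}$ extends $k_n$. These sequences belong to $W$ because $\bP_\alpha$ is $\kappa$-closed. Their limits need not survive, but they are twins.
\end{proof}

\begin{lemma}\label{separation}
Assume $(\dagger_\beta)$. Let $\nu\in I$, and let $\dlhd$ be a $\bP_\beta\times\bC_\nu$-name for a tree order on $\lambda$ with no branches. Let $x_\xi,y_\xi\in[\xi,\lambda)$ for all $\xi<\lambda$. Then any twins for $\bP_\beta$ can be extended to twins $P$ and $Q$ such that $\forall_P\xi\,\forall_Q\zeta$, every common extension of $p_\xi$ and $q_\zeta$ forces
$$\Vdash_{\bC_\nu}\neg(x_\xi\dlhd y_\zeta).$$
\end{lemma}

\begin{proof}
Say that $s\in\bC_\nu$ \emph{separates} a pair of systems $(P,Q)$ if $\forall_P\xi\,\forall_Q\zeta$ we have $(u,s)\Vdash\neg(x_\xi\dlhd y_\zeta)$ for every $u\leq p_\xi,q_\zeta$. This persists when the systems are extended.

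\begin{claim}
Given twins $P,Q$ and $s_0\in\bC_\nu$, there are twins $P'\leq P$ and $Q'\leq Q$ that are separated by some $s\leq s_0$.
\end{claim}

\begin{proof}
By Lemma \ref{survival}(a) take a generic $H\times K$ for $\bP_\beta\times\bC_\nu$ such that $P$ and $Q$ survive $H$ and $s_0\in K$. By Lemma \ref{survival}(b) it is enough to find surviving extensions separated by some $s\in K$.

A surviving $P'\leq P$ \emph{accepts} $z<\lambda$ if there is $s\in K$ with $\forall_{P'}\xi:(p'_\xi,s)\Vdash z\dlhd x_\xi$. It \emph{rejects} $z$ if the same holds for the negation. Make the same definitions on the side of $Q$, using $y_\zeta$. Given any system and any $s$, we can extend each $(p_\xi,s)$ to a pair $(p'_\xi,s_\xi)$ that decides whether $z\dlhd x_\xi$. Lemma \ref{filters}(3) then makes $s_\xi$ and the decision constant almost everywhere. So by density in the quotient by $H\times K$, every surviving extension on either side has a surviving extension that accepts or rejects $z$.

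Suppose first that some $z$ is accepted by an extension on one side and rejected by an extension on the other. If $\xi>z$ and $x_\xi\lhd y_\zeta$ in a tree order, then $z\lhd x_\xi$ is equivalent to $z\lhd y_\zeta$. So any $s\in K$ below both witnesses separates the two extensions.

Suppose there is no such $z$. Each $z$ is accepted or rejected by some extension of $P$, so no $z$ is accepted by one extension of $Q$ and rejected by another. Let $b\in W[H][K]$ be the set of $z$ accepted by some extension of $Q$. If $z<z'$ are in $b$ then a single surviving $Q'$ accepts both, so for some $s\in K$ we have $\forall_{Q'}\zeta:(q'_\zeta,s)\Vdash z\dlhd z'$. As $Q'$ survives, no member of $H\times K$ forces the opposite. Thus $b$ is a chain, and so $b\subseteq\eta$ for some $\eta<\lambda$.

By Lemma \ref{filters}(3) there are densely many pairs $(Q',s)$ for which one of the following holds:
\begin{itemize}
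\item There is $z\geq\eta$ with $\forall_{Q'}\zeta:(q'_\zeta,s)\Vdash z\dlhd y_\zeta$.
\item $\forall_{Q'}\zeta:(q'_\zeta,s)\Vdash$ ``$y_\zeta$ has no predecessor in $[\eta,\zeta)$''.
\end{itemize}
Take such a pair with $Q'\leq Q$ surviving and $s\in K$. The first alternative is excluded by the choice of $\eta$. If $\xi\geq\eta$ and $\zeta>x_\xi$ then $x_\xi\in[\eta,\zeta)$, so $s$ separates $(P,Q')$.
\end{proof}

Apply the claim repeatedly, each time with $s_0$ incompatible with all the lower parts $s$ already obtained, and take limits of twins at limit stages. Since $\bC_\nu$ is $\kappa$-cc, after fewer than $\kappa$ steps we have twins that are separated by every member of a maximal antichain. By the completeness of the filters they are as required.
\end{proof}

\subsection{The chain condition}

\begin{proposition}\label{chain}
The statement $(\dagger_\alpha)$ holds for all $\alpha<\theta$. Hence $\bP_\alpha$ is $\lambda$-cc for all $\alpha\leq\theta$.
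\end{proposition}

\begin{proof}
Any $\lambda$-many conditions of $\bP_\theta$ lie in an earlier $\bP_\alpha$, so the second sentence follows from the first. Assume $(\dagger_\beta)$ for all $\beta<\alpha$, and let $P^0$ and $Q^0$ be twins for $\bP_\alpha$. We build a descending sequence of twins $P^n,Q^n$ with traces $h^n$.

Given $P^n$ and $Q^n$, first strengthen their $\bS$-co-ordinates so that a single infinite $\mu<\kappa$ bounds the sizes of the functions appearing in almost all the $p^n_\xi$ and $q^n_\zeta$. For $\beta\in\dom h^n$ choose enumerations, possibly with repetition,
\begin{align*}
\{\xi\}\cup(\dom f^{p^n_\xi}_\beta-\xi)&=\{x^{\beta,i}_\xi\mid i<\mu\},\\
\{\zeta\}\cup(\dom f^{q^n_\zeta}_\beta-\zeta)&=\{y^{\beta,k}_\zeta\mid k<\mu\}.
\end{align*}
There are fewer than $\kappa$ tuples $(\beta,\nu,i,k)$ with $\beta\in\dom h^n$, $\nu\in c^{h^n}_\beta\cap I$ and $i,k<\mu$. For each in turn, apply Lemma \ref{separation} to the restrictions of the current twins to $\beta$, the sequences $x^{\beta,i}$ and $y^{\beta,k}$, and the $\nu$th name $\dlhd^\beta_\nu$ of the task at stage $\beta$. Put back the higher co-ordinates each time, and take limits at limit stages. Call the resulting twins $P^{n+1}$ and $Q^{n+1}$.

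Let $P$ and $Q$ be limits of the two $\omega$-sequences, with trace $h$. Then $\forall_P\xi\,\forall_Q\zeta$ we have the following:
\begin{enumerate}[(i)]
\item $\xi<\zeta$, $p_\xi\leq p^0_\xi$, $q_\zeta\leq q^0_\zeta$, $p_\xi|\xi=q_\zeta|\zeta=h$ and $p_\xi|\zeta=p_\xi$.
\item Let $\beta\in\dom h$, $\nu\in c^h_\beta\cap I$, $x\in\dom f^{p_\xi}_\beta-\xi$ and $y\in\dom f^{q_\zeta}_\beta-\zeta$. Then every common extension of $p_\xi\upharpoonright\beta$ and $q_\zeta\upharpoonright\beta$ forces $\Vdash_{\bC_\nu}\neg(x\dlhd^\beta_\nu y)$.
\end{enumerate}
For (ii), note that $\beta$, $x$ and $y$ all appear at some finite stage. So does $\nu$, because a point that enters $c^h_\beta$ only at the limit has cofinality $\omega$ and is not in $I$.

Fix such $\xi$ and $\zeta$, which we may take from given sets in $F_{P^0}$ and $F_{Q^0}$. By (i) we have $\dom p_\xi\cap\dom q_\zeta=\dom h$. Define $u$ on $\dom p_\xi\cup\dom q_\zeta$ by copying the co-ordinates outside $\dom h$, and for $\beta\in\dom h$ putting
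$$u(\beta):=(c^h_\beta\cup\{\rho\},\ f^{p_\xi}_\beta\cup f^{q_\zeta}_\beta).$$
Here $\rho<\kappa$ is a successor ordinal above $\max c^h_\beta$ that is large enough for clause (3) of Definition \ref{defQ}, and the second entry is a function by (i).

We check by induction on $\beta$ that $u\upharpoonright\beta$ is a condition below $p_\xi\upharpoonright\beta$ and $q_\zeta\upharpoonright\beta$. Only clause (4) at $\beta\in\dom h$ needs attention. If $x<y$ both come from $p_\xi$, or both from $q_\zeta$, then it is already forced. In the remaining case $x$ and $y$ are as in (ii). So $u$ is a common extension of $p^0_\xi$ and $q^0_\zeta$.
\end{proof}

\section{Construction of the model}\label{construction}

We continue in Setting \ref{cardinals}, with $W=V[G]$, a frame $\vec\bC\in V$, and the injections $e_y$ of the last section.

\subsection{Removing branches}

The following device is due to Baumgartner \cite{Baumgartner}.

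\begin{lemma}\label{pruning}
A tree order on $\lambda$ with at most $\lambda$ branches has a thick set $Y$ that contains no unbounded chain. Moreover, in any outer model where $\lambda$ is regular, each new branch has unbounded intersection with $Y$.
\end{lemma}

\begin{proof}
List the branches $b_\eta$ without repetition in order type at most $\lambda$. The sets $t_\eta:=b_\eta-\bigcup_{\eta'<\eta}b_{\eta'}$ are pairwise disjoint, and $t_\eta$ is a non-empty final segment of $b_\eta$. Let $Y$ be the complement of $\bigcup_\eta(t_\eta-\{\min t_\eta\})$. It meets every branch in a bounded set. If $y\notin Y$ is an immediate successor of $z$ then $z$ and $y$ are consecutive members of some $t_\eta$, so $z$ determines $y$. Thus $Y$ is thick.

Let $b$ be a branch in an outer model with $b\cap Y$ bounded. Each member of $b-Y$ lies in some $t_\eta$ with $\min t_\eta\in b\cap Y$. So one $t_\eta$ contains unboundedly many of them, and $b=b_\eta$.
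\end{proof}

\subsection{The iteration}

In $W$ we define an iteration of length $\theta$ as in Section \ref{preparatory}, writing $H$ for its generic and $H_\beta$ for the restrictions. Suppose $\bP_\beta$ has been defined. By Proposition \ref{chain}, $\bP_\beta$ and each $\bP_\beta\times\bC_\nu$ are $\lambda$-cc of size at most $\lambda$. So Corollary \ref{fewBranches} allows us to use Lemma \ref{pruning} in their extensions. There are two kinds of stage.

Call $\gamma\in(\lambda,\theta)$ a \emph{sealing stage} if $\gamma$ is inaccessible in $V$ and $\bP_\gamma\in V[G_\gamma]$. In this case put $U_\gamma:=V[G_\gamma][H_\gamma]$. In $W[H_\gamma]$ the cofinality of $\gamma$ is $\lambda$, so fix a cofinal $C\subseteq\gamma$ of order type $\lambda$. Let $T_\gamma$ be the tree of pairs $(\xi,x)$ with $\xi\in C$ and $x\in\mathcal P(\xi)\cap U_\gamma$, ordered by end-extension. It has size $\lambda$, so we identify it with a tree order on $\lambda$ and take $Y$ from Lemma \ref{pruning}. Every name in the task at $\gamma$ is the check name for the intersection of this order with $Y^2$. This is a task, because an unbounded chain added by a forcing of size at most $\kappa$ has an unbounded subset in the ground model.

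At any other stage $\beta$, bookkeeping hands us a sequence in $W[H_\beta]$ of $\bC_\nu$-names $\dlhd_\nu$ for tree orders on $\lambda$. Let $\dot Y_\nu$ name the set given by Lemma \ref{pruning}, and use as the task the names for the intersections of $\dlhd_\nu$ with $\dot Y_\nu^2$. Such a sequence of names is coded by a subset of $\lambda$, the iteration is $\lambda$-cc, and $2^\lambda=\theta$ in $W$. So we can arrange that every such sequence in $W[H]$ is handled at some stage.

\begin{lemma}\label{prepared}
In $W[H]$ the cardinal $\kappa$ is supercompact, $\lambda=\kappa^+$, $2^\kappa=\theta=\kappa^{++}$, and $\Sp(\vec\bC)$ holds.
\end{lemma}

\begin{proof}
The forcing $\bM*\dot\bP_\theta$ is $\kappa$-directed closed, and $\bP_\theta$ is $\lambda$-cc of size $\theta$. This gives all but the last assertion. For that, take the stage at which a given sequence of names is handled. The names $\dot Y_\nu$ chosen there, and the club and function added there, witness the required instance of $\Sp(\vec\bC)$. They still do so in $W[H]$, since the $\bC_\nu$-forcing relation is absolute for statements whose quantifiers range over $\lambda$.
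\end{proof}

The sealing stages yield guessing, much as specialisation does in \cite{VW}.

\begin{lemma}\label{guessingHolds}
If $\theta$ is supercompact in $V$ then guessing holds at $\kappa^{++}$ in $W[H]$.
\end{lemma}

\begin{proof}
We begin with the effect of a sealing stage.

\begin{claim}
Let $\gamma$ be a sealing stage and $x\in W[H]$ a subset of $\gamma$ whose proper initial segments lie in $U_\gamma$. Then $x\in U_\gamma$.
\end{claim}

\begin{proof}
Let $Y$, $D$ and $f$ be the objects from stage $\gamma$, and fix $\nu\in D\cap I$. Suppose $Y$ contains an unbounded chain in $W[H]$. We may assume $f$ is constant on it. Some member $y$ of the chain has $\kappa$-many predecessors in it, and the injection $e_y$ maps them all below $\nu$, which is absurd. So by Lemma \ref{pruning} every branch of $T_\gamma$ in $W[H]$ lies in $W[H_\gamma]$. In particular $x\in W[H_\gamma]$, and Lemma \ref{approximation} gives $x\in U_\gamma$.
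\end{proof}

The conditions of $\bP_\theta$ lie in $V$, so we may regard $\bM*\dot\bP_\theta$ as a $\theta$-cc poset contained in $V_\theta$. Let $\chi$ be large and regular, and let $\dot a\in\mathcal H(\chi)$ be a name. By supercompactness there is in $V$ a model $N_0\prec\mathcal H(\chi)$ containing $\dot a$ and the forcing, together with an inaccessible $\gamma\in(\lambda,\theta)$, such that $N_0\cap V_\theta=V_\gamma$, ${}^{<\gamma}N_0\subseteq N_0$, and each subset of $V_\gamma$ is the intersection of $V_\gamma$ with a member of $N_0$. (Reflect these properties of $j``\mathcal H(\chi)$, for a suitable embedding $j$.) Put $N:=N_0[G*H]$.

Every antichain of the forcing that lies in $N_0$ belongs to $V_\gamma$. Using nice names, it follows that $N\cap V=N_0$, that $\gamma$ is a sealing stage, and that the bounded subsets of $\gamma$ in $N$ lie in $U_\gamma$.

A subset of $N$ of size $\kappa$ consists of the values of $\kappa$-many names from $N_0$. These are covered by a subset of $N_0$ in $V$ of size less than $\lambda$, and this subset is a member of $N_0$. That proves clause (1) of Definition \ref{guessing}.

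If $x$ is as in clause (2) then $x\in U_\gamma$ by the claim. So there is $R\subseteq V_\gamma$ in $V$ with
$$x=\{\xi\mid\exists m\in G_\gamma\,\exists p\in H_\gamma:(m,p,\xi)\in R\}.$$
Take $R^*\in N_0$ with $R^*\cap V_\gamma=R$, and define $x^*\in N$ in the same way from $R^*$, $G$ and $H$. By elementarity the witnesses for any $\xi<\gamma$ can be found in $V_\gamma$, so $x^*\cap\gamma=x$.
\end{proof}

\subsection{The final model}

Let $\vec\bC$ be the frame of Subsection \ref{prikry} if $\tau=\omega$, and that of Subsection \ref{radin} if $\tau=\omega_1$. It depends only on $V_\kappa$, so it is the same in $V$ and in $W[H]$. By Lemma \ref{prepared} we can form the corresponding forcing $\bR$ in $W[H]$. Take a generic $J$ that makes $\kappa$ into the strong limit $\aleph_\tau$.

Since $\bR$ is $\kappa^+$-cc and has size $2^\kappa$, in $W[H][J]$ we have $\lambda=\aleph_{\tau+1}$ and $2^\kappa=\theta=\aleph_{\tau+2}$. Corollary \ref{noSuslin} applies by Lemma \ref{prepared}, and if $\theta$ is supercompact then Proposition \ref{treeProperty} applies by Lemma \ref{guessingHolds}. This establishes Theorem \ref{main} in the following form.

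\begin{theorem}
Let $\kappa<\lambda$ be supercompact, $\theta>\lambda$ inaccessible, and $\tau\in\{\omega,\omega_1\}$. There is a forcing extension in which $\kappa=\aleph_\tau$ is a strong limit, $2^{\aleph_\tau}=\aleph_{\tau+2}$, there are no $\aleph_{\tau+1}$-Suslin trees, and forcing with any well-pruned $\aleph_{\tau+1}$-Aronszajn tree collapses $\aleph_{\tau+1}$. If $\theta$ is supercompact then the tree property holds at $\aleph_{\tau+2}$ in this extension.
\end{theorem}

Using instead the frame for ordinary Prikry forcing, we obtain:

\begin{corollary}
Under the same hypotheses there is a forcing extension in which $\kappa$ is supercompact, and Prikry forcing with any normal measure on $\kappa$ forces that there are no $\kappa^+$-Suslin trees.
\end{corollary}

As $\kappa$ is inaccessible in $W[H]$ and $\kappa^+$ is preserved, our final models contain \emph{special} $\kappa^+$-Aronszajn trees, meaning ones that are unions of $\kappa$-many antichains. We end by showing that no preparation could make all the trees special, so some exceptional nodes are unavoidable in Proposition \ref{antichains}. The example imitates Todor\v cevi\'c's construction of a tree from a Cohen real \cite{Todorcevic}.

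\begin{proposition}
The forcing of Subsection \ref{prikry} always adds a non-special $\kappa^+$-Aronszajn tree.
\end{proposition}

\begin{proof}
In the ground model take the classical sequence of injections $d_\beta:\beta\rightarrow\kappa$ for $\beta<\kappa^+$, any two of which differ at fewer than $\kappa$ points of their common domain. In the extension let $n(\xi)$ be the least $k$ with $\xi<\nu_k$, and let $T$ be the tree of initial segments of the functions $n\circ d_\beta$. Its levels have size at most $\kappa$. A cofinal branch would give a function from $\kappa^+$ to $\omega$ whose fibres have order type at most $\kappa$, so $T$ is Aronszajn.

Suppose $p$ forces that $\dot g:T\rightarrow\kappa$ is injective on chains. For each $\beta$ of ground model cofinality $\kappa$ choose $(s_\beta,X_\beta)\leq p$ deciding $\dot g(n\circ d_\beta)$. By Fodor's lemma there are $\beta<\beta'$ with the same decided value and the same lower part $s\in\bC_\nu$, such that $d_\beta\cap(\kappa^+\times\nu)=d_{\beta'}\cap(\kappa^+\times\nu)$. The values taken by $d_\beta$ and $d_{\beta'}$ at points where they differ lie in an interval $[\nu,\rho)$ with $\rho<\kappa$. Extend $(s,X_\beta\cap X_{\beta'})$ by one entry above $\rho$. The result forces $n\circ d_\beta\subsetneq n\circ d_{\beta'}$, which is a contradiction.
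\end{proof}

\end{document}
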